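\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defin}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\Rl}{\operatorname{Re}}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\fl}{\operatorname{fl}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}

\title{A special Lagrangian fibration of a compact Calabi-Yau threefold.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a compact Calabi-Yau threefold, with a Ricci-flat metric of holonomy $SU(3)$, which is fibred over the $3$-sphere by special Lagrangian tori. The fibration is defined on the whole manifold, singular fibres included. The main step is a stability theorem for the fibration of the product of an elliptic surface and a $2$-torus near a nodal fibre. It applies to perturbations of the Calabi-Yau structure which keep a symmetry of order three. No continuous symmetry is assumed.
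\end{abstract}

\section{Introduction}

A special Lagrangian torus in a Calabi-Yau threefold moves in a $3$-parameter family, which is the right size for a fibration. Strominger, Yau and Zaslow \cite{syz} proposed that mirror symmetry is a duality between such fibrations, some of whose fibres are singular. On incomplete manifolds, families of special Lagrangian submanifolds can be prescribed with much freedom. This was shown by Matessi \cite{mat}, extending a theorem of Bryant \cite{bry}. One would like to know whether a family can be continued through its singular members until it fibres a compact manifold with its Ricci-flat metric. We show that this happens for some metrics with holonomy $SU(3)$. To our knowledge these are the first such examples.

A Calabi-Yau (CY) structure $(\Omega,\omega)$ consists of a K\"ahler form and a holomorphic volume form which, at each point, are isomorphic to the standard ones on $\C^n$. Its metric is Ricci-flat. A submanifold, or an integral current without boundary, is special Lagrangian (sL) if it is calibrated by $\Rl\Omega$. Up to orientation this means that $\omega$ and $\Img\Omega$ vanish on it. Following Gross \cite{gross} and Joyce \cite{jfib}, an \emph{sL fibration} is a continuous surjection each of whose fibres is the support of an sL integral cycle.

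We use McLean's theorem \cite{mcl} in the following form. The sL deformations of a compact sL submanifold $L$ form a manifold, and $n\mapsto\iota_n\omega|_L$ identifies its tangent space with the harmonic $1$-forms on $L$. Hence the periods of a primitive of $\omega$ are local coordinates on it. These submanifolds persist under small changes of the CY structure which keep $\omega|_L$ and $\Img\Omega|_L$ exact. The deformations of a torus foliate a neighbourhood of it if no non-zero harmonic $1$-form has a zero. We also use freely the compactness theorem for integral currents, the monotonicity formula and Allard's theorem \cite{gmt}.

The compact Ricci-flat manifolds known to have sL fibrations come from flat tori and hyperk\"ahler manifolds by taking products and quotients. On simply connected threefolds, fibrations were found for a degenerate metric by Gross and Wilson \cite{gw1}, and for a K\"ahler metric which is not Ricci-flat by Goldstein \cite{gold}. For the Ricci-flat metric, Li \cite{li} and Blum and Liu \cite{bl} have proved the metric SYZ conjecture: near a polarised maximal degeneration there is an sL fibration of an open set of almost full volume. This open set avoids the singular fibres. On fibre products of elliptic surfaces, Lu \cite{lu} found sL tori, and Elmi \cite{elmi} fibred an open subset using a singular metric.

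The difficulty with singular fibres was explained by Joyce \cite{jfib,ju1}. The simplest singular fibre is a nodal curve times a circle, whose two sheets meet along a curve. This is an infinitely degenerate situation. Joyce argued that after a perturbation the fibration should be merely continuous, with new kinds of singular fibres over a set of codimension one, and he constructed $U(1)$-invariant local models for this. A compact manifold with holonomy $SU(3)$ has no Killing fields, so these models do not apply to it directly.

\section{Summary of main results}

\begin{thm}\label{main}
There are a compact simply connected CY threefold $(X,\Omega,\omega)$, with holonomy $SU(3)$, and an sL fibration $f:X\to S^3$ with the following properties.

(i) Outside eight disjoint closed annuli in $S^3$, the map $f$ is a smooth fibre bundle with fibre $T^3$.

(ii) Every fibre is a continuous image of $T^3$ and is an sL cycle of multiplicity one. All fibres are homologous, and they are smooth outside $24$ disjoint elliptic curves in $X$.
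\end{thm}

We obtain $X$ in Section~\ref{global} by gluing two products of an elliptic surface and a $2$-torus. The gluing of the metrics is known \cite{kov,dy,tal}. The idea of gluing sL fibrations in this way appears in Auroux \cite{aur}. The problem is to make the product fibrations survive the perturbation which makes the glued metric Ricci-flat. This is Theorem~\ref{local}, stated in Section~\ref{setup}.

Its proof is a continuity method. The tori have a period $a$, and we follow them as long as $a\ne0$, with estimates independent of $a$. A symmetry of order three forces them to be asymptotically $U(1)$-invariant at small scales, so their blow-ups are solutions of Joyce's equations. We study these in Section~\ref{inv}. In Section~\ref{shape} we bound the tori, and in Section~\ref{forms} we show that their harmonic forms have no zeros. In Section~\ref{sing} we prove that the limits as $a\to0^+$ and $a\to0^-$ agree. In Section~\ref{fib} we prove that the limiting fibres are disjoint. We never need to classify their singularities.

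The counting of zeros by winding numbers is modelled on Joyce \cite{ju1}. The comparison of three consecutive scales is a device of Simon \cite{simon}.

\section{$U(1)$-invariant sL submanifolds}\label{inv}

On $\C^3$ put
\[
z_3=x+iu,\qquad z_1z_2=v+iy,\qquad 2\mu=|z_1|^2-|z_2|^2,
\]
\[
r^2=|z_1|^2+|z_2|^2=2\sqrt{\mu^2+v^2+y^2},\qquad \phi=\arg z_1 .
\]
We call $\{r=0\}$ the axis. Let $\xi$ generate the action $(e^{it}z_1,e^{-it}z_2,z_3)$ of $U(1)$, and let $\Z_3\subset U(1)$. On a level set of $\mu$,
\begin{equation}\label{flat}
\omega=dx\wedge du+r^{-2}dv\wedge dy,\qquad
\Img\Omega=d\phi\wedge(dv\wedge dx-dy\wedge du)+\dots,
\end{equation}
where the omitted terms do not contain $d\phi$.

The orthogonal projection onto a complex subspace $W$ has trace $\dim_\C W$ on every Lagrangian plane. So on an sL submanifold $|dx|^2+|du|^2=1$, $\Delta r^2=4$ and $\Delta\mu=0$.

An sL plane containing $\xi\neq0$ is tangent to a level set of $\mu$. By (\ref{flat}), either $dx=dy=0$ on it, or it is a graph over $(x,y)$ modulo $\xi$. An invariant graph $\mu=a$, $u=u(x,y)$, $v=v(x,y)$ is sL when it satisfies Joyce's equations
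\begin{equation}\label{joyce}
u_x=v_y,\qquad v_x=-r^2u_y .
\end{equation}
Then $u_x^2+r^2u_y^2=|du|^2/|dx|^2$, and the quotient metric is conformal to $dx^2+r^{-2}dy^2$. Thus an invariant function $h$ is harmonic when $h_{xx}+(r^2h_y)_y=0$. For $U=h_x$ and $V=-r^2h_y$ this gives
\begin{equation}\label{lin}
U_x=V_y,\qquad U_y=-(V/r^2)_x,\qquad (V/r^2)_{xx}+V_{yy}=0 .
\end{equation}
By Hopf's lemma, if $V$ changes sign on a connected open set, it has a zero there with $dV\ne0$.

The \emph{mass ratio} of a current in a ball of radius $R$ is its mass there divided by $4\pi R^3/3$. We write $\II$ for the second fundamental form.

\begin{defin}
Let $\cE_K$ be the set of multiplicity one sL cycles $E=\{\mu=a,\ u=u(x,y),\ v=v(x,y)\}$, with $u,v$ continuous on $\R^2$, such that:

(i) off the axis $E$ is smooth, $|dx|\ge1/K$ and $r|\II|\le K$;

(ii) all mass ratios of $E$ are at most $2$;

(iii) $v_x$ does not change sign on any component of $\R^2\setminus S$, where $S\subset\{y=0\}$ is the set over which $E$ meets the axis.
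\end{defin}

By (i), $|u_x|$, $r|u_y|$, $|v_x|/r$ and $|v_y|$ are at most $K$. Since $r^2\ge2|y|$, the class $\cE_K$ is closed under dilations and non-empty limits. It contains the \emph{pairs of planes} $a=0$, $u=\lambda x+\text{const}$, $v=\lambda y$.

\begin{lem}\label{structure}
(i) If $S$ contains an interval, then $E$ is a pair of planes.

(ii) On every $E\in\cE_K$, $r|\II|$ is bounded by a constant independent of $K$.

(iii) Let $E_i\in\cE_{K_i}$ have points $p_i$ with $r=1$, $z_3=0$ and $|dx|\to0$. Then a subsequence converges to a current whose tangent cone at infinity has density $2$ and lies in $\{x=0\}$.
\end{lem}

\begin{proof}
(i) Near the arc over the interval, the halves $y>0$ and $y<0$ of $E$ have no boundary, since the arc has zero area. So $E$ has density at least $2$ along the arc. By monotonicity it is a cone about each point of the arc. It is therefore the product of a line in the axis with a union of $2$-planes, and (\ref{joyce}) gives the claim.

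(ii) Otherwise rescale by $|\II|$ at points where $r|\II|$ is nearly maximal and tends to infinity. The limit is complete, non-flat, and invariant under a translation orthogonal to the axis. So it is a line times an sL surface in $\C^2$, that is, a holomorphic curve for another complex structure. On this surface $dx\wedge du$ has a sign, so its Gauss map lies in a closed hemisphere. A complete holomorphic curve in $\C^2$ whose Gauss map omits an open set is flat \cite{co}. This is a contradiction.

(iii) By (ii), the $E_i$ subconverge from $p_i$ to an immersed invariant sL submanifold, complete for the metric $r^{-2}g$. On its quotient $dx\wedge du$ has a sign and vanishes at the base point. Apply the rotation $(e^{i\pi/4}z_1,e^{i\pi/4}z_2,-iz_3)$, which makes it a graph near that point. The strong maximum principle for $V=v_x$ in (\ref{lin}) gives $v_x=u_y=0$. Rotating back, the limit is a component of $\{x=0,\ y=y_0,\ \mu=a,\ r>0\}$. If $(y_0,a)\ne0$, this has density $2$ at infinity and we are done.

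Otherwise it is a plane $P$ with the $u$-axis removed. The limit current has density greater than one at every point of this line. If not, by Allard's theorem $E_i$ would be a smooth invariant graph over $P$ near that point. It would then be smooth along an arc of the axis, contrary to (i). So the limit current minus $P$ contains the line and has mass ratios at most one. It is a Lagrangian plane containing $\partial_u$, and so lies in $\{x=0\}$.
\end{proof}

We call $E$ \emph{connected} if it is not a pair of planes. Then $S$ is nowhere dense in $\{y=0\}$. An invariant harmonic function $h$ on a component of $E\cap\{r>0\}$ is \emph{monotone} if $h_y$ does not change sign. Let $Q_R$ be the part of $E$ over the box $|x|\le R$, $|y|\le R^2$. Its top and bottom edges are given by $y=\pm R^2$.

\begin{lem}\label{mono}
Let $h$ be monotone on a component of $E\cap\{r>0\}$, where $E\in\cE_K$. Then $r|\nabla dh|\le C(K)|dh|$. If $E$ is connected, then $\osc_{Q_R}h=O(R^{3/2})$ as $R\to\infty$. If $E$ is a connected cone, then $h$ is a linear combination of $1,x,u$.
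\end{lem}

\begin{proof}
The first statement follows from (\ref{lin}) and the Harnack inequality for $V$.

Let $E$ be connected and $N(R)=\osc_{Q_R}h$. A dense set of vertical lines avoids $S$, so $h$ takes its extreme values in $Q_R$ on the top and bottom edges. For large $R$, the first statement and the interior gradient estimate give $R|dh|\lesssim N(R)$ where $|x|\le2R$ and $R^2/2\le|y|\le4R^2$. Hence $N(2R)\lesssim N(R)$, and $h$ has polynomial growth.

If $E$ is a cone, then $S=\{0\}$ and $h$ is a finite sum of homogeneous harmonic functions. These correspond to eigenfunctions of a Sturm--Liouville problem on a circle. The leading term is monotone. If it is not constant, it is a multiple of $x$ or is strictly monotone in $y$, so it has at most two zeros on the circle. By the oscillation theorem it is a combination of the first two non-constant eigenfunctions. These are $x$ and $u$. Indeed $x$ has two zeros, and $u$ has the same eigenvalue and is independent of $x$.

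In general, along any sequence $R\to\infty$ the rescalings of $E$ and $h/N(R)$ subconverge to a cone and a non-constant function of polynomial growth which is monotone in $y$. On a pair of planes this limit is a pair of harmonic polynomials $h_\pm(s,r)$, where $s$ is length along the common line. Suppose $h_y\ge0$. Then $\pm r^{-1}\partial_rh_\pm$ is a non-negative harmonic polynomial on $\R\times\R^4$, hence a constant $k_\pm$. So $h_\pm=\pm k_\pm(r^2/2-s^2)$ plus an affine function of $s$. As $h_+\ge h_-$ on the line, we get $h_\pm=\lambda s+c_\pm$. For either kind of cone, then, $\limsup N(2R)/N(R)\le2$.
\end{proof}

The next lemma is where the symmetry of order three is essential.

\begin{lem}\label{liou}
Let $w$ be a $\Z_3$-invariant harmonic function on a component of $E\cap\{r>0\}$, with mean zero on each orbit. Then $w=0$ if either

(i) $|w|\lesssim r^\gamma$ with $0<\gamma<3$, or

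(ii) $|w|\lesssim r^{7/4}|dh|$ with $h$ monotone.
\end{lem}

\begin{proof}
We may take $w$ to be a Fourier mode of order at least three. Then $\Delta|w|\ge9|w|/r^2$ where $w\ne0$. Let $P=(1+|z|^2)^{1/2}$, $p=|\nabla r|\le1$ and $q=|\nabla P|\le1$. Since $\Delta r^2=4$ and $\Delta P^2=6$, the function $B=r^sP^t$ with $s,t\ge0$ satisfies
\begin{align*}
r^2\Delta B/B&\le s(2-2p^2)+t(3-2q^2)+(sp+tq)^2\\
&\le 2s+3t+(s+t)\max(s+t-2,0).
\end{align*}
Suppose that $|w|\lesssim B$, that $s>0$, and that the last expression is less than $9$. For small $\delta$, the ratio of $|w|$ to $(r^\delta+r^{-\delta})P^\delta B$ tends to zero at the axis and at infinity, and has no positive maximum. So $w=0$. Taking $(s,t)=(\gamma,0)$ proves (i). Taking $(s,t)=(3/4,3/2)$ proves (ii) for connected $E$, because $r|dh|\lesssim P^{3/2}$ by Lemma~\ref{mono}.

On a plane minus a line, $k=|\partial_rh|/r$ is a non-negative harmonic function on $\R^5$ minus a line. It is a constant plus the Newtonian potential of a measure on the line, so $k\lesssim P^3/r^3$. By (\ref{lin}), $|\nabla dh|\lesssim k$. Hence $|dh|\lesssim P^3/r^2$ and $|w|\lesssim P^3r^{-1/4}$. The singularity of the mode $w$ is removable, and $w$ is a polynomial. It is $O(P^{11/4})$ on an open cone, so its degree is at most two. A polynomial of this degree has no mode of order three or more.
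\end{proof}

\section{Perturbations of a nodal fibration}\label{setup}

Let $(M,\Omega_M,\omega_M)$ be a CY surface, and let $J$ be the complex structure with K\"ahler form $\Rl\Omega_M$. Let $\pi$ be a proper $J$-holomorphic elliptic fibration of $M$ over a disc, whose only singular fibre $F=\pi^{-1}(0)$ has type $I_1$. Suppose that $\Z_3$ acts non-trivially on $M$, preserving $\Omega_M$, $\omega_M$ and $\pi$. It fixes the node $o$.

Let $T^2=\C/(\Z+i\beta\Z)$, with coordinate $x+iu$. The product structure $(\Omega_0,\omega_0)$ on $M\times T^2$ has the sL fibres
\[
F_b=\{\pi=b_1+ib_2,\ u=b_3\}.
\]
We write $|b|=|b_1+ib_2|$ and $\cC=\{o\}\times T^2$. Regarding $u$ as real valued, $\omega_0$ has a primitive $\sigma_0=\sigma_M-u\,dx$. After shrinking the disc, we choose its holomorphic coordinate so that the period of $\sigma_0$ on the vanishing cycle is $2\pi b_1$, and we write $a=b_1$. Let $4R_M$ be the radius of the disc. On each side of $a=0$ the three periods of $F_b$ are continuous up to $a=0$, and they determine $b$.

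We need one hypothesis on the metric of $F$. Let $\tilde F$ be its normalisation, with a holomorphic coordinate $\zeta$ such that $0$ and $\infty$ lie over $o$. Let $\nu$ be the unit vector field in the direction of increasing $|\zeta|$. For $x',x''\in S^1=\R/\Z$, let $\cG$ solve $\Delta\cG=\delta_{(0,x')}-\delta_{(\infty,x'')}$ on $\tilde F\times S^1$. Let $d$ be the distance to the two poles of $\cG$, and $\varrho$ the distance to $\cC$. The hypothesis is that, for some $c>0$ and all $x',x''$,
\begin{equation}\tag{P}
\nu\cG\ge c\,\varrho/d^3 .
\end{equation}
We shall see that (P) holds when $\tilde F$ is close to a surface of revolution.

Now let $(\Omega,\omega)$ be a $\Z_3$-invariant CY structure on $M\times T^2$ such that $\omega-\omega_0$ is exact and $\int_{F_b}\Img\Omega=0$. Let $\eps$ be its distance from $(\Omega_0,\omega_0)$ in $C^k$. Here $k$ is large and fixed, as only finitely many derivatives are used. Choose a primitive $\sigma=\sigma_0+O(\eps)$ of $\omega$. For $\eta>0$ and $\eps$ small in terms of $\eta$, McLean's theorem gives sL tori $L_b$ near $F_b$, for $\eta/2\le|b|\le3R_M$, on which $\sigma$ has the periods of $\sigma_0$ on $F_b$. They form a smooth fibration.

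\begin{thm}\label{local}
Assume (P). If $\eta$ is small, and $\eps$ is small in terms of $\eta$, the family $L_b$ extends over $|b|\le3R_M$ to an sL fibration of a neighbourhood of $F\times T^2$. It is a smooth torus bundle outside the annulus $\Pi=\{a=0,\ |b|\le\eta/2\}$. Each $L_b$ is a continuous image of $T^3$, has multiplicity one, is homologous to $F_b$, and is smooth outside $\cC$.
\end{thm}

The proof ends in Section~\ref{fib}. We first choose coordinates. In them we use the notation of Section~\ref{inv}, and we extend $r$ away from $\cC$ as a function comparable to $\varrho$.

\begin{lem}\label{coord}
Near $\cC$ there are $\Z_3$-equivariant coordinates $z_1,z_2,z_3$, with $x$ of period one and $\cC$ as the axis, and a function $\psi(z_3)=O(\eps)$, such that
\[
\Omega=dz_1\wedge dz_2\wedge dz_3+O(r),\quad
g=e^{-\psi}(|dz_1|^2+|dz_2|^2)+e^{2\psi}|dz_3|^2+O(r).
\]
They converge to product coordinates as $\eps\to0$. On any sL submanifold, with $\Delta_\psi=\Delta+2\nabla\psi\cdot\nabla$,
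\[
\Delta\varrho^2=4+O(r),\qquad \Delta(e^{-\psi}\mu)=O(r),\qquad \Delta_\psi z_3=O(r).
\]
\end{lem}

\begin{proof}
The fixed curve $\cC$ is complex and totally geodesic. Let $z_3$ be a uniformising coordinate on it, with metric $e^{2\psi}|dz_3|^2$. The normal bundle is the sum of two eigenbundles. Choose sections $e_1,e_2$ of these, of length $e^{-\psi/2}$, with $\Omega(e_1,e_2,\partial_x)=1$, and use the exponential map. The trace identity of Section~\ref{inv} gives everything except the last formula.

Along $\cC$ the Hessian of $z_3$ is $-d\psi\otimes dz_3-dz_3\otimes d\psi+\langle\nabla\psi,\nabla z_3\rangle_\cC\, g_\cC$, and $g_\cC$ has trace one on Lagrangian planes. So it suffices to replace $z_3$ by $z_3-\frac14\langle\nabla\psi,\nabla z_3\rangle_\cC\,\varrho^2$.
\end{proof}

The next definition involves large constants $K,K'$ and small constants $r_0,\delta_0$. We take $r_0$ small in terms of $K$, and $\delta_0$ small in terms of $r_0$. We choose $K$ in Section~\ref{shape} and $K'$ in Section~\ref{forms}. We treat $a>0$. For $a<0$ one replaces $z_1$ by $z_2$ and puts $\phi=-\arg z_2$.

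\begin{defin}
A $\Z_3$-invariant embedded sL torus $L$ is \textbf{admissible}, with label $b$, if the following hold.

(A1) It contains a normal graph over $(F\times\{u=b_3\})\cap\{r>r_0/2\}$ of $C^2$ norm at most $\delta_0$. The rest of $L$ lies in $\{r\le r_0\}$.

(A2) On the \textbf{neck} $L\cap\{r\le2r_0,\ |y|\le r_0^2\}$ we have $|z_1|\ge r/3$, and $(x,y,\phi)$ is a diffeomorphism onto $\Sigma\times S^1$, where $\Sigma=\R/\Z\times[-r_0^2,r_0^2]$. The periods of $L$ are those of $F_b$.

(A3) Where $r\le3r_0$ we have $|\xi^\perp|\le r^{7/4}$, $|dx|\ge1/K$ and $r|\II|\le K$.

(A4) Let $\cH$ be the space of harmonic $1$-forms with zero period on the $\phi$-circles. Every $\theta\in\cH$ satisfies $r|\nabla\theta|\le K'|\theta|$ on $L$, and $|\theta(\xi^\top)|\le r^{7/4}|\theta|$ where $r\le3r_0$.
\end{defin}

The periods are taken on a $\phi$-circle, an $x$-circle, and a loop which crosses the neck with $x,\phi$ constant and closes up over a fixed path. The group $\Z_3$ acts trivially on $H^1(L)$, so harmonic forms are invariant. A non-zero $\theta\in\cH$ has no zeros, by (A4). We write $\theta=dh$ on the cover of the neck on which $x$ is real valued.

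Near $o$ there are equivariant $J$-holomorphic coordinates with $\pi=\zeta_1\zeta_2$. The circle action preserving $\zeta_1\zeta_2$ has generator $\xi+O(r^2)$. The harmonic forms on a fibre of $\pi$ are the real parts of its holomorphic forms. It follows that, for small $|b|\neq0$, the tori $F_b$ satisfy all the above inequalities strictly, with $O(r^2)$ in place of $r^{7/4}$. So the $L_b$ with $\eta/2\le|b|\le\eta$ and $a\neq0$ are admissible when $\eps$ is small.

From now on implicit constants may depend on $K,K',r_0$, but not on $L$, $\eps$ or $\eta$. By (A3), $L$ has bounded geometry at scale $r$. Elliptic estimates therefore let us differentiate the bounds by powers of $r$ below, losing a factor $r$ each time. For $\xi^\perp$ one uses $d(e^{-\psi}\mu)=-\iota_\xi\omega+O(r^2)$ and Lemma~\ref{coord}. A bar denotes the mean over $\phi$, and $\rho(x)$ is the mean of $r^2$ over the circle $(x,0)$.

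The slopes $|u_x|$, $r|u_y|$, $|v_x|/r$, $|v_y|$ are bounded. The difference $\partial_\phi-\xi$ is tangent to the fibres of $(x,y,\phi)$, so $|\partial_\phi-\xi|\lesssim|\xi^\perp|$. Thus
\begin{equation}\label{fluct}
u-\bar u=O(r^{7/4}),\qquad v-\bar v,\ \mu-\bar\mu=O(r^{11/4}),
\end{equation}
and the metric of $L$ is independent of $\phi$ up to a relative error $O(r^{3/4})$. Averaging the coefficients of $\Delta$, we find for any function $h$ that
\begin{equation}\label{comm}
|\Delta(h-\bar h)|\lesssim\sup\big(|\Delta h|+r^{-1/4}(|dh|+r|\nabla dh|)\big),
\end{equation}
the supremum being over the circle.

The Liouville form of $\C^2$ is $\mu\,d\phi+\frac12|z_2|^2d\arg(v+iy)$. By (\ref{fluct}), its second term has integral $O(r^{7/2})$ over a $\phi$-circle. Integrating $\omega$ over a spanning disc, we get
\begin{equation}\label{flux}
\overline{e^{-\psi}\mu}=a+O(r^3).
\end{equation}
In particular $|z_1|\ge r/2$, $r^2\gtrsim|a|$ and $r^2\approx|y|+\rho(x)$.

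Finally we average the Laplace equation. Let $A^{ij}$, for $i,j\in\{x,y\}$, be the mean of $\sqrt{\det g}\,g^{ij}$. Up to a relative error $O(r^{3/4})$ it is $\operatorname{diag}(e^{-2\psi},e^\psi r^2)$. On $\Sigma$ we evaluate $\psi$ at $x+i\bar u$ and define
\[
\star dh=A^{xj}h_j\,dy-A^{yj}h_j\,dx,\qquad \vartheta=e^{2\psi}\star dx,\qquad \kappa=e^{4\psi}\det A .
\]
Then $\vartheta=(1+O(r^{3/4}))dy+O(r^{7/4})dx$ and $\kappa=e^{3\psi}r^2(1+O(r^{3/4}))$. Subscripts $1,2$ denote derivatives along the frame dual to $(dx,\vartheta)$.

The mean of a product differs from the product of the means by the mean of the product of the two fluctuations. Averaging an equation in divergence form therefore costs only a relative error $O(r^{3/2})$. From Lemma~\ref{coord} we get $d\vartheta=O(r^{1/2})\,dx\wedge dy$. Writing $d\bar u=U\,dx-V\vartheta/\kappa$, so that $e^{2\psi}\star d\bar u=V\,dx+U\vartheta$, we also get
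\begin{equation}\label{sysu}
U_1-V_2=O(r^{1/2}),\qquad U_2+(V/\kappa)_1=O(|V|/\kappa).
\end{equation}
For $\theta=dh\in\cH$, (A4) gives $h-\bar h=O(r^{7/4}|\theta|)$. Writing $d\bar h=e^{2\psi}(U\,dx-V\vartheta/\kappa)$, we get in the same way
\begin{equation}\label{sysh}
U_1-V_2=O(r^{1/2}|\theta|),\qquad U_2+(V/\kappa)_1=-2\psi_2U+O(|V|/\kappa).
\end{equation}

\section{The shape of admissible tori}\label{shape}

A \emph{degenerating sequence} is a sequence of admissible tori with $\eps\to0$ and $|b|\to0$. We pass to subsequences without comment. A statement which holds eventually along every degenerating sequence holds whenever $\eps$ and $|b|$ are small. In this section (A4) is neither assumed nor used.

\begin{lem}\label{conv}
A degenerating sequence converges to $F\times S^1$ as currents, and smoothly away from $\cC$.
\end{lem}

\begin{proof}
The limit is calibrated by $\Rl\Omega_M\wedge dx-\Img\Omega_M\wedge du$. The second term has integral zero on it, and the first is itself a calibration. So the limit is a sum of products of $J$-holomorphic curves with circles $u=\text{const}$. Its homology class shows that it is a single $F_{b'}$. Allard's theorem gives smooth convergence at its smooth points. If $|b'|\ne0$, the periods would converge to those of $F_{b'}$, contrary to $|b|\to0$.
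\end{proof}

\begin{lem}\label{slopes}
Along a degenerating sequence there are sets $Z\subset\R$, of measure tending to zero, with the following property. For $\lambda\notin Z$, the function $\bar u-\lambda x$ has no critical point and is strictly monotone along both boundary lines of the universal cover of $\Sigma$.
\end{lem}

\begin{proof}
Use the notation of (\ref{sysu}). Critical points are solutions of $(U,V)=(\lambda,0)$. At such a point
\[
U_1V_2-U_2V_1=U_1^2+\kappa U_2^2+O(r^{1/2}|U_1|).
\]
So either the point is a non-degenerate saddle, or $|dU|\lesssim r^{1/2}$ there. In the second case we call $\lambda$ a bad value.

Yomdin's theorem \cite{yom} says that a function with bounded $C^5$ norm on the unit square maps the set where its gradient is at most $\gamma$ to a set of measure $O(\gamma^{3/4})$. The part of $\Sigma$ where $r\approx2^{-i}$ is covered by $O(2^i)$ rectangles of sides comparable to $r$ and $r^2$. After rescaling, each has $\gamma\approx r^{3/2}$ and contributes $O(r^{9/8})$. So the bad values coming from $r\le r'$ have measure $O(r'^{1/8})$. On $r\ge r'$ we have $U\to0$ by Lemma~\ref{conv}. Thus the measure of the set of bad values tends to zero.

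Let $Z$ consist of the bad values and a shrinking interval containing the boundary values of $\bar u_x$. For $\lambda\notin Z$, the form $d\bar u-\lambda\,dx$ has winding number zero on $\partial\Sigma$, and all its zeros have index $-1$. So it has none.
\end{proof}

A \emph{blow-up} of a degenerating sequence is a non-empty limit of dilations about points of $\cC$, at scales tending to zero. Every blow-up belongs to $\cE_K$. Indeed it is invariant by (A3), and the mass bound follows from Lemma~\ref{conv} and monotonicity. If $v_x$ changed sign, then $(u_x,v_x)$ would be a local diffeomorphism at some zero of $v_x$. The sets $Z$ would then contain a fixed interval.

\begin{lem}\label{decay}
Let $0<\gamma<3$. Along a degenerating sequence, let $w$ be $\Z_3$-invariant functions on the necks with $\bar w=0$ and $|\Delta w|\lesssim r^{\gamma-2}$. If they are uniformly bounded in $C^1$ wherever $r$ is bounded below, then $|w|+r|dw|\lesssim r^\gamma$.
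\end{lem}

\begin{proof}
If the maximum of $|w|/r^\gamma$ tends to infinity, blow up at the maximum point and normalise $w$. The limit contradicts Lemma~\ref{liou}(i). The gradient bound follows by elliptic estimates.
\end{proof}

By (\ref{comm}), this applies to the fluctuation of $e^{-\psi}\mu$, with $\gamma=2.9$. Together with (\ref{flux}) it gives $e^{-\psi}\mu-a=O(r^{2.9})$, and so
\begin{equation}\label{better}
|\xi^\perp|=O(r^{1.9}).
\end{equation}
Consequently $r^{-1/4}$ may be replaced by $r^{-0.1}$ in (\ref{comm}).

It remains to improve the bound on $|dx|$. The danger is that $L$ looks like a pair of planes over very many scales, and that these planes slowly rotate. We prevent this by a topological observation.

\begin{lem}\label{saddle}
Let $k$ be a function on the universal cover of $\Sigma$, with $dk$ periodic and nowhere zero, which is strictly monotone on both boundary lines. Then there are no numbers $c,\gamma,\lambda_\pm$ and no box $|x-x_0|\le R$, $|y|\le R^2$ such that

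(i) $\lambda_+\lambda_-<0$ and $R|\lambda_\pm|>3\gamma>0$;

(ii) $|k-c|\le\gamma$ on the segment $x=x_0$ of the box;

(iii) $|k-c-\lambda_\pm(x-x_0)|\le\gamma$ on the edges $y=\pm R^2$.
\end{lem}

\begin{proof}
Each level set of $k$ is a single arc, so the sets $\{k>c+2\gamma\}$ and $\{k<c-2\gamma\}$ are connected. Each contains two opposite corners of the box. Join these corners inside the set, and close up the path using two half-edges and the segment $x=x_0$. The two loops meet only along that segment, where they cross once. This is impossible in the plane.
\end{proof}

Given $x_0$, let $Q_R$ be the part of the neck over the box above, and put
\[
\fl(R)=R^{-1}\osc_{Q_R}u+R^{-2}\sup\nolimits_{Q_R}(|v|+|\mu|).
\]

\begin{lem}\label{approx}
There is an absolute constant $C_0$, and for each $t\in(0,\frac12)$ there is a $\delta>0$ independent of $K$, with the following property. Suppose $\eps,R,\fl(R)\le\delta$. Let $h$ be $\Z_3$-invariant on $Q_R$, with oscillation $N$, and suppose $|\Delta h|\le\delta N/R^2$ or $|\Delta_\psi h|\le\delta N/R^2$. Then there are functions $l_\pm=c_\pm+\lambda_\pm(x-x_0)$, with $R|\lambda_\pm|\le C_0N$, such that for $t^2\le s\le\frac12$
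\[
\min(l_+,l_-)-C_0s^2N\le h\le\max(l_+,l_-)+C_0s^2N\quad\text{on }Q_{sR},
\]
and $|h-l_\pm|\le C_0s^2N$ on the edges $y=\pm s^2R^2$ of $Q_{sR}$.
\end{lem}

\begin{proof}
Rescale so that $R=N=1$, and let $\delta\to0$. By (A2) the necks converge with multiplicity one to the pair of planes $u=\text{const}$, $v=\mu=0$. The convergence is smooth off the axis. There $h$ converges to two bounded harmonic functions, which extend across the axis. By $\Z_3$-invariance their first order Taylor polynomials $l_\pm$ depend only on $x$.

To control $h$ near the axis, consider the region $|x-x_1|\le\gamma$, $|y|\le\gamma^3$. The function $2\gamma^{-2}\big((x-x_1)^2-r^2+3\gamma^3\big)$ is eventually non-negative there, with Laplacian at most $-1$. It is at least $2$ where $|x-x_1|=\gamma$, and is $O(\gamma)$ where $x=x_1$. By the maximum principle, at $x=x_1$ the function $h$ lies within $O(\gamma)$ of the interval spanned by its values on $|y|=\gamma^3$. Now let $\gamma\to0$.
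\end{proof}

Let $N(R)=\osc_{Q_R}h$. The lemma gives $N(sR)=n(s)+O(s^2N(R))$, where
\[
n(s)\approx|c_+-c_-|+sR(|\lambda_+|+|\lambda_-|).
\]
Fix $t$ small, and the corresponding $\delta$. Under the hypotheses of the lemma, for $p=\frac32$ and for $p=\frac12$,
\begin{equation}\label{three}
N(tR)\ge t^pN(R)\quad\Longrightarrow\quad N(t^2R)\ge t^pN(tR).
\end{equation}
For $p=\frac32$ this holds because $n(t^2)\gtrsim t\,n(t)$ and the errors are of lower order. For $p=\frac12$ it holds because the hypothesis forces $|c_+-c_-|\gtrsim n(t)$.

The same is true of $N(R)=\min_\lambda\osc_{Q_R}(u-\lambda x)$, provided $R$ is small and $N(R)\ge R^2$. In that case Lemma~\ref{coord} gives the hypothesis on $\Delta_\psi$, and $n(s)\approx|c_+-c_-|+sR|\lambda_+-\lambda_-|$.

\begin{lem}\label{drift}
Consider a sequence of admissible tori, in which $K$ may vary, with $\eps\to0$ and with sets $Z$ as in Lemma~\ref{slopes}. Let $q\in\cC$, $x_0=x(q)$ and $R^-\le R^+\to0$. Suppose that $\fl(R^+)\to0$, and that for each $s>0$ the mass ratios about $q$ at the radii $sR^\pm$ tend to $2$. Then $\fl\to0$ uniformly on $[R^-,R^+]$.
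\end{lem}

\begin{proof}
Otherwise, for some fixed $\delta'\in(0,\delta]$, there is a largest $R$ in the interval with $\fl(R)=\delta'$. By monotonicity the limit at scale $R$ is a cone. Let $R_i=t^iR^+$, with $R_m\ge R>R_{m+1}$; then $m\to\infty$. Let $\lambda_i$ minimise $\osc_{Q_{R_i}}(u-\lambda x)$, and call the minimum $e_iR_i$. We have $e_{i+1}\le e_i/t$ and $|\lambda_{i+1}-\lambda_i|\lesssim e_i$. Also $e_0,\lambda_0\to0$, and $e_m-e_{m-1}\to0$ because the limit is a cone. We divide the indices up to $m$ into three ranges, some of which may be empty.

Let $i_1$ be the first index with $e_i\ge R_i$ and $e_{i+1}\ge t^{1/2}e_i$. Before it, $e_{i+1}\le t^{1/2}e_i+R_i/t$, so $\sum_{i\le i_1}e_i\to0$. After it both inequalities persist, by (\ref{three}).

Let $i_2$ be the first index after $i_1$ with $e_{i+1}\ge t^{-1/2}e_i$. For $i_1<i<i_2$, apply Lemma~\ref{approx} at the radius $R_{i-1}$. On $Q_{R_i}$, both the error and $|c_+-c_-|$ are $O(t^{1/2}e_iR_i)$. Hence $|\lambda_+-\lambda_-|\approx e_i$. By Lemma~\ref{saddle}, the middle third of the interval between the two slopes of $u$ lies in $Z$. So $Z$ contains an interval of length comparable to $e_i$ within distance $O(e_i)$ of $\lambda_i$. By the Vitali covering lemma, in this range both $e_i$ and the total displacement of $\lambda_i$ are $O(|Z|)$.

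From $i_2$ on, $e_i$ grows geometrically, by (\ref{three}). Since $e_m-e_{m-1}\to0$, the sum of the $e_i$ in this range tends to zero.

Thus $e_m,\lambda_m\to0$, and $u=0$ on the limit cone. This cone is invariant. By (\ref{joyce}), $dv=d\mu=0$ at its regular points, so $v=\mu=0$ by homogeneity. Then $\fl(R)\to0$, a contradiction.
\end{proof}

\begin{prop}\label{geom}
There are arbitrarily large $K$ for which the inequalities in (A1)--(A3) are eventually strict along every degenerating sequence.
\end{prop}

\begin{proof}
By Lemma~\ref{conv}, (\ref{flux}), (\ref{better}) and Lemma~\ref{structure}(ii), only $|dx|\ge1/K$ is in question. Suppose that for every large $K$ equality occurs along a degenerating sequence. Then $r\to0$ at the points of equality, and blowing up gives $E_K\in\cE_K$ as in Lemma~\ref{structure}(iii).

Take a diagonal sequence with $K\to\infty$ and $|Z|\to0$ whose dilations, at some scales $R^-$, converge to a cone of density $2$ in $\{x=0\}$. On $F\times S^1$ we have $\fl(R)=O(R)$, and the mass ratios are at most $2+O(R)$. So we can arrange the hypotheses of Lemma~\ref{drift}. Then $\fl(R^-)\to0$, and the cone does not lie in $\{x=0\}$.
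\end{proof}

We fix such a $K$, together with $r_0$ and $\delta_0$.

\section{Harmonic forms on admissible tori}\label{forms}

For $\theta\in\cH$, let $\|\theta\|$ be the supremum of $|\theta|$ over $\{r\ge r_0\}$.

\begin{lem}\label{outer}
Along a degenerating sequence let $\theta\in\cH$ with $\|\theta\|=1$. Away from $\cC$, $\theta$ converges to a non-zero form $U_0\,dx+dh_0$, where $U_0$ is a constant and $h_0$ is a real multiple of an average of the functions $\cG$. The components of this form along $\partial_x$ and $\nu$ have no common zero. With constants depending only on $M$, it satisfies
\[
r|\nabla\theta|\lesssim|\theta(\nu)|,\qquad |\theta(\xi^\top)|\lesssim r^2|\theta| .
\]
\end{lem}

\begin{proof}
The limit exists by (A4). Let $U$ be the period of $\theta$ on the $x$-circle. On the neck, $h-Ux$ is single valued and has Laplacian $O(\eps)$, while $\Delta\varrho^2\ge3$. So up to $O(\eps)$ it lies between its extreme boundary values. It has bounded oscillation on each of the two boundary tori. Hence the limit $h_0$ is bounded above near one of the circles $\zeta=0,\infty$, and bounded below near the other. Therefore $\Delta h_0$ is a positive measure on the first circle minus a positive measure, of the same mass, on the second. This gives the form of $h_0$.

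We have $|\nabla d\cG|\lesssim d^{-3}$. By $\Z_3$-invariance the gradient of $\cG$ along $\tilde F$ vanishes on the two circles, so it is $O(r/d^3)$. For the same reason the conformal factor of $\tilde F$ has no linear term at $0$ or $\infty$. So $\partial\cG/\partial\arg\zeta$ is bounded, and it vanishes to third order on the circles. As $\xi^\top=\pm\partial/\partial\arg\zeta+O(r^2)$, we get $|\xi^\top\cG|\lesssim r^3/d^3$. Now use (P) and average.
\end{proof}

Define $\tau\ge0$ on $L$ by $\tau^2=1-|\nabla\varrho|^2$. By Lemma~\ref{coord}, $\Delta\log\varrho=2\tau^2/\varrho^2+O(1/r)$. The volume form of the neck is comparable to $dx\,dy\,d\phi$, and $r^2\ge2|y|$. Integrating over the neck gives
\begin{equation}\label{tilt}
\int\tau^2/r^2\lesssim1 .
\end{equation}
Up to an angle $O(\tau+r^{3/4})$, the tangent plane of $L$ contains $\xi$ and the radial direction of $\C^2$. Being Lagrangian, it is then spanned by these and a vector parallel to the axis. It follows that
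\begin{equation}\label{tilt2}
r|\bar u_y|+|\kappa_1|/r\lesssim\tau+r^{3/4},
\end{equation}
where $\tau$ may be evaluated at any point of the circle.

\begin{lem}\label{sign}
Blow up a degenerating sequence at points $p$, at the scale $r(p)\to0$. Normalise $\theta\in\cH$ to have length one at $p$ in the rescaled metric. Then, on the component containing $p$, its limit is $dh$ with $h$ monotone.
\end{lem}

\begin{proof}
By (A4) the limit exists, is invariant and has no zeros. Use the notation of (\ref{sysh}). Fix small $\gamma,Y>0$ and work on $\Sigma_Y=\{|y|\le Y\}$, where $(U,V)\ne0$. Put
\[
s=\gamma(|y|+\rho(x)),\qquad \ell=\log|U|,\qquad n=V/U,\qquad m=n/s .
\]
Let $\chi\ge0$ be a smooth function supported in $[-1,1]$, with $\chi(0)>0$. For $\alpha=\alpha_1dx+\alpha_2\vartheta$, put $|\alpha|^2=\alpha_1^2+\kappa\alpha_2^2$ and $I\alpha=\alpha_2dx-\alpha_1\vartheta/\kappa$. Then $I\alpha\wedge\alpha=|I\alpha|^2dx\wedge\vartheta$. We shall prove
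\begin{equation}\label{cacc}
\limsup\int_{\Sigma_Y}\chi(m)\,s\,|I\,dm|^2\,dx\wedge\vartheta\lesssim\gamma+\sqrt Y/\gamma .
\end{equation}

Where $|m|\le1$ we have $|\theta|\approx|U|$. There (\ref{sysh}) and (\ref{tilt2}) give
\[
d\ell=I\,dn+n\,I\,d\ell+O\big(r^{1/2}+(\gamma+\eps)\tau\big).
\]
The second term is $O(r|d\ell|)$. Since $|\rho'|\lesssim\sqrt\rho$, substituting $n=sm$ gives
\[
d\ell=s\,I\,dm+\gamma m\sgn(y)\,dx+O(rs|I\,dm|+e),
\]
where $e=r^{1/2}+(\gamma+\eps)\tau+\gamma\sqrt\rho/r$. For small $Y$ it follows that
\[
d\ell\wedge dm\ge\big(\tfrac12s|I\,dm|^2-Ce^2/s\big)\,dx\wedge\vartheta+\gamma m\sgn(y)\,dx\wedge dm .
\]
Multiply by $\chi(m)$ and integrate. By (\ref{tilt}) and $r^2\approx|y|+\rho$,
\[
\int e^2/s\lesssim\sqrt Y/\gamma+(\gamma+\eps)^2/\gamma+\gamma .
\]
The term containing $\sgn(y)$ contributes $O(\gamma)$, by Stokes' theorem on each half of $\Sigma_Y$, because $m\chi(m)$ has a bounded primitive.

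The left side is the integral of $\ell\chi(m)\,dm$ over the two boundary circles. On each circle this equals $-\oint G(m)\,d\ell$, where $G'=\chi$. We apply Lemma~\ref{outer}. If $h_0$ is constant, then $d\ell\to0$. Otherwise $V\ne0$ on the circle, and $|U_x|\lesssim|V|/r^2$ there. As $m$ omits zero, we may choose $G$ separately for $m>0$ and $m<0$ so that it vanishes for $|m|\ge1$. Where $|m|\le1$ we have $|\ell_x|\lesssim\gamma$. So the boundary term is $O(\gamma)$, and (\ref{cacc}) is proved.

Suppose that the limit of $V$ changes sign. Then it has a zero with $dV\ne0$ and $U\ne0$. Let $R=r(p)$. Near this zero $|dn|\approx1$ and $s\approx\gamma R^2$. So $\chi(m)\approx1$ on a strip of length about $R$ and width about $s$. This strip has $dx\,dy$-measure about $R^2s$, and on it $|I\,dm|\approx1/(Rs)$. The integral in (\ref{cacc}) is therefore eventually bounded below by a constant independent of $\gamma$ and $Y$. Choosing $\gamma$ and then $Y$ small gives a contradiction.
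\end{proof}

\begin{prop}\label{nozero}
If $K'$ is large, then eventually along every degenerating sequence the inequalities in (A4) are strict for $\theta\neq0$, and no non-zero harmonic $1$-form on $L$ has a zero.
\end{prop}

\begin{proof}
Where $r$ is bounded below, strictness follows from Lemma~\ref{outer}. At points $p$ with $R=r(p)\to0$, the first inequality is strict by Lemmas~\ref{sign} and~\ref{mono}, since $C(K)$ does not depend on $K'$.

Suppose the second is an equality at such points. Put $w=(h-\bar h)/(R^{7/4}|\theta(p)|)$. By (\ref{better}), $|\partial_\phi w(p)|\to1$. By the improved form of (\ref{comm}), the rescaled Laplacian of $w$ is locally $O(R^{0.15})$. The limit of $w$ contradicts Lemma~\ref{liou}(ii).

We now treat the third harmonic form. Extend $d\phi$ from the neck to a closed invariant form $\Phi$ on $L$, uniformly bounded with its derivatives outside the neck. Let $\theta_a$ be the harmonic form in its class. For any function $k(x,y)$ with compact support in the interior of $\Sigma$, the form $\Xi=*(k\,dx\wedge dy)$ is coclosed. Near $y=0$ take $k$ to be the mean of $\sqrt{\det g}/|\partial_\phi|^2$.

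In flat space, $d\phi-\xi^\flat/r^2=|z_2|^2r^{-2}d\arg(v+iy)$. This form vanishes on $\xi$, on the radial direction and on the directions of the axis. So $|\Phi-\Xi|\lesssim(\tau+r^{3/4})/r$. By (\ref{tilt}),
\[
\|\theta_a-\Phi\|_{L^2}\le\|\Xi-\Phi\|_{L^2}\lesssim1 .
\]
Hence $|\theta_a|\lesssim r^{-3/2}$. Write $\theta_a=d(\phi+h_a)$ on the neck. The proof of (\ref{comm}) applies to $\phi+h_a$ and gives $|\Delta(h_a-\bar h_a)|\lesssim r^{-7/4}$. Lemma~\ref{decay}, with $\gamma=\frac14$, then gives $\theta_a(\xi^\top)=1+O(r^{1/4})$.

Suppose that $\theta_a-\theta$ vanishes at $p$, with $\theta\in\cH$. If $r(p)\to0$, then $|\theta_a(\xi^\top)|\le r^{7/4}|\theta_a|\lesssim r^{1/4}$ at $p$, which is false. So $r(p)$ is bounded below. The limit of $\theta_a$ differs from $\pm d\arg\zeta$ by the differential of a harmonic function of finite energy, so it equals $\pm d\arg\zeta$. This has no component along $\partial_x$ or $\nu$. By Lemma~\ref{outer} it is not parallel at $p$ to the limit of $\theta/\|\theta\|$. This is a contradiction.
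\end{proof}

\begin{cor}\label{exist}
For small $\eta$ and $\eps$, the family $L_b$ extends smoothly to all $b\notin\Pi$. For $|b|\le\eta$ and $a\ne0$ its members are admissible. The map from its total space to $M\times T^2$ is a local diffeomorphism.
\end{cor}

\begin{proof}
Continue the tori along a path in $\{a>0,\ |b|\le\eta\}$, using periods as coordinates. Admissibility is an open condition by Propositions~\ref{geom} and~\ref{nozero}. It is closed because $r^2\gtrsim a$ gives uniform bounds. The continuation depends only on the homotopy class of the path. Since the region retracts onto its part $|b|\ge\eta/2$, the result is single valued. The case $a<0$ is the same. The last claim follows from Proposition~\ref{nozero}.
\end{proof}

\section{The singular fibres}\label{sing}

Extend the projection $(x,y,\phi)$, whose fibres have affine coordinates $(u,v,\mu)$, to a projection with affine fibres along the rest of $F\times S^1$. Admissible tori are then parametrised by maps from a fixed $T^3$. These maps are uniformly Lipschitz in $x$, $\sgn(y)\sqrt{|y|}$ and $\phi$. So as $b'\to b\in\Pi$ with $a'\neq0$, the tori $L_{b'}$ subconverge to an sL cycle, and their periods converge.

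The limit is a graph of multiplicity one, smooth outside $\cC$. It satisfies (\ref{fluct}), with $\mu=O(r^{11/4})$. We may therefore use $\phi=\arg z_1$ on it, whichever side $b'$ came from. This does not change its periods, since $\sigma$ has period zero on the $\phi$-circles.

\begin{prop}\label{unique}
For small $\eta$ and $\eps$, the limit depends only on $b$.
\end{prop}

\begin{proof}
Let $f^1,f^2$ parametrise two limits. On $\Sigma$ put
\[
U=\bar u^2-\bar u^1,\qquad V=\bar v^2-\bar v^1,\qquad R^2=|\bar v^1|+|\bar v^2|+|y|,
\]
where the superscripts on $\bar u,\bar v$ are indices. About each point with $R>0$, consider the rectangle of sides $cR$ and $cR^2$, with $c$ so small that $R$ is nearly constant on a few times this rectangle. Let $D$ be the supremum over it of $|U|/R+|V|/R^2$. Fix a small $\gamma$. Choose a cut-off function $\chi$, smooth at scale $R$, equal to $1$ where $D\le\gamma/2$ and to $0$ where $D\ge\gamma$. By Lemma~\ref{conv}, $R\to0$ uniformly on $\{\chi<1\}$ as $\eps,\eta\to0$. We put $\chi=1$ outside the neck.

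Let $\bar f^i$ be the invariant graph $(u,v,\mu)=(\bar u^i,\bar v^i,0)$. Join $f^1$ to $f^2$ by the homotopy $f_t$ made of three segments in the fibres,
\[
f^1\ \longrightarrow\ \bar f^1+\chi(f^1-\bar f^1)\ \longrightarrow\ \bar f^2+\chi(f^2-\bar f^2)\ \longrightarrow\ f^2 .
\]
On $T^3\setminus\{y=0\}$ we get closed forms
\[
\alpha=\int f_t^*(\iota_{\dot f_t}\omega)\,dt,\qquad \beta=-\int f_t^*(\iota_{\dot f_t}\Img\Omega)\,dt .
\]

Where $\chi>0$, both graphs have $r\approx R$, and by interpolation they are $C^1$-close at scale $R$. (For small $R$ we use (\ref{fluct}), and otherwise Lemma~\ref{conv}.) On an sL plane, $-\iota_n\Img\Omega=*\,\iota_n\omega$. So where $\chi=1$ we have $\alpha\wedge\beta\gtrsim|f^2-f^1|^2\,\mathrm{vol}$. On the neck, the mean of the right side is at least a constant times $U^2+V^2/R^2$.

Now take a rectangle centred at a point with $\chi<1$. Rescale it to unit size, keep the letter $R$ for the original scale, and let $H=1+\sup|U|$. We claim that
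\[
\alpha=-c_1U\,dx+c_2V\,dy,\qquad \beta=-(V\,dx+U\,dy)\wedge d\phi+c_3\,dx\wedge dy,
\]
with $c_1\approx1$, $1\lesssim c_2\lesssim|y|^{-3/4}$ and $|c_3|\lesssim H|y|^{-3/4}$, up to errors. The errors are $O(R^{3/4}H)$ in the components without $dy$, and $O(R^{3/4}H|y|^{-3/4})$ in the others.

Where $\chi>0$ this follows from (\ref{flat}) and (\ref{fluct}). Where $\chi=0$, the first and third segments have length $O(R^{3/4}r^{7/4})$. Along them $\partial_x,\partial_y,\partial_\phi$ have lengths $O(1),O(1/r),O(r)$, so they contribute only to the errors. On the middle segment the graphs are invariant. If $r_t$ is the value of $r$ there, then
\[
|\dot f_t|\lesssim H/r_t,\qquad|\partial_x|\lesssim1/r_t,\qquad|\partial_y|\lesssim|y|^{-1/2},\qquad|\partial_\phi|\lesssim r_t,
\]
and $\omega,\Omega$ differ from their models in Lemma~\ref{coord} by $O(Rr_t)$. Since $v$ is affine in $t$ and $|\bar v^1|+|\bar v^2|+|y|\approx1$,
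\[
\int dt/r_t\lesssim1,\qquad\int dt/r_t^2\lesssim|y|^{-1/4}.
\]
Together with (\ref{flat}) this proves the claim.

Thus on the rectangle
\[
\alpha\wedge\beta=\big(c_1U^2+c_2V^2+O(R^{3/4}H^2|y|^{-3/4})\big)\,dx\wedge dy\wedge d\phi .
\]
The functions $U,V$ have bounded H\"older seminorms, and $D\ge\gamma/2$ at the centre. So the integral of $U^2+V^2$ over the rectangle is at least $c(\gamma)H^2$. Cover $\{\chi<1\}$ by such rectangles with bounded overlap. For small $\eps,\eta$ the errors are absorbed, and in the original scale
\begin{equation}\label{energy}
\int_{T^3}\alpha\wedge\beta\gtrsim\int_\Sigma(U^2+V^2/R^2)+\int_{\{\chi=1\}}|f^2-f^1|^2 .
\end{equation}

On the other hand, $\alpha=(f^2)^*\sigma-(f^1)^*\sigma-d\int\sigma(\dot f_t)\,dt$. The function $\int\sigma(\dot f_t)\,dt$ and the coefficient of $dx\wedge d\phi$ in $\beta$ are continuous across $y=0$. Indeed, where $R>0$ their integrands on the middle segment are $O(1/r_t)$, which is uniformly integrable. As $R\to0$, the path tends to a segment in $\cC$ and the coefficient tends to zero. The two limits have equal periods, so $\alpha$ has a continuous primitive on $T^3$. Apply Stokes' theorem outside $\{|y|<y_0\}$ and let $y_0\to0$. We find $\int\alpha\wedge\beta=0$. By (\ref{energy}), $U=V=0$. Hence $\chi=1$ and $f^1=f^2$.
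\end{proof}

We denote this limit by $L_b$. The family is now defined and continuous for all $|b|\le3R_M$.

\section{From the family to a fibration}\label{fib}

To separate two fibres which pass through the same point of $\cC$ we need one more estimate. For $\theta=dh\in\cH$ and given $x_0$, put
\[
N(R)=\osc_{Q_R}h,\quad T=\bar h(x_0,R^2)-\bar h(x_0,-R^2),\quad U_\pm=\bar h_x(x_0,\pm R^2).
\]

\begin{lem}\label{axis}
Fix $H>0$. If $\eps,|b|,R$ are small, $L$ is admissible and $\rho(x_0)\le HR^2$, then
\[
|T|+R|U_++U_-|\gtrsim N(R)\gtrsim R^{3/2}\|\theta\| .
\]
\end{lem}

\begin{proof}
It suffices to argue along a degenerating sequence with $R\to0$. Let $t,\delta$ be as in (\ref{three}). Fix a small $R_0$ such that $\fl<\delta/2$ on $F\times S^1$ at all radii up to $R_0$.

Normalise $N(R_0)=1$. By (A4), $\|\theta\|\lesssim1$. As in the proof of Lemma~\ref{outer}, $h$ is then locally bounded, and it converges to $U_0x+c_\pm$ on the two sides of the neck. By the maximum principle, $N(R')\to|c_+-c_-|+2|U_0|R'$ for fixed $R'$. So the hypothesis of (\ref{three}) holds at $R_0$ with $p=\frac32$. If $U_0=0$ it also holds with $p=\frac12$.

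Let $R_*$ be the smallest radius with $\fl\le\delta$ on $[R_*,R_0]$. Then $R_*\to0$. Iterating (\ref{three}) gives, for the same values of $p$,
\begin{equation}\label{double}
N(R')\gtrsim(R'/R'')^pN(R'')\qquad(R_*\le R'\le R''\le R_0).
\end{equation}

Let $q\in\cC$ have coordinate $x_0+i\bar u(x_0,0)$, and consider scales $R'\in[R,R_*]$. A blow-up about $q$ at such scales is connected. Otherwise Lemma~\ref{drift} would give $R_*/R'\to0$. On a connected blow-up, $h$ converges, after normalisation, to a non-constant monotone function, by Lemma~\ref{sign}. The oscillations converge too, by the maximum principle on boxes whose vertical sides avoid $S$.

By compactness, $N(R'/2)\gtrsim N(R')$ at all these scales. By compactness and the last statement of Lemma~\ref{mono}, there is also a $\gamma>0$ such that $N(R'/2)\ge2^{-3/2}N(R')$ unless the mass ratio about $q$ changes by at least $\gamma$ between $\gamma R'$ and $R'/\gamma$. By monotonicity, this exception occurs at a bounded number of dyadic scales. With (\ref{double}), this proves the second inequality.

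For the first, blow up at the scale $R$ and normalise $N(R)=1$. Suppose that the left side tends to zero. If the blow-up is connected, then $T=0$ forces the monotone limit to be $\lambda x+c$, and $U_++U_-=0$ forces $\lambda=0$. This is impossible.

If the blow-up is a pair of planes, then $R_*/R\to0$. By (\ref{double}) the limit is a pair of functions $\lambda_\pm x+c'_\pm$. By the barrier in Lemma~\ref{approx}, this pair has oscillation one on the unit box. Our assumption gives $c'_+=c'_-$, and so $\lambda_+=-\lambda_-\ne0$. Then (\ref{double}) fails for $p=\frac12$, so $U_0\ne0$. Therefore $\bar h$ is strictly monotone on the boundary lines. It has no critical points, by (A4) for small $r$ and by the convergence to $U_0\,dx$ elsewhere. The same barrier gives condition (ii) of Lemma~\ref{saddle}, and that lemma is contradicted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Let $W=\{|\pi|<2R_M\}\times T^2$, and for $p\in W$ let $B_p=\{b:p\in L_b\}$. It suffices to show that each $B_p$ is a single point. The map $p\mapsto B_p$ then has closed graph and is continuous. The remaining claims follow from Corollary~\ref{exist} and Section~\ref{sing}.

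\emph{The sets $B_p$ are non-empty and connected.} The pairs $(b,p)$ with $p\in L_b\cap W\setminus\cC$ form a topological manifold, which maps properly to the connected manifold $W\setminus\cC$. The degree is one, as we see at a point with $|\pi|=R_M$. Over the connected set $b\notin\Pi$, the map is an orientation preserving local diffeomorphism.

The $L^2$ norm of $\theta\in\cH$ is bounded by its periods, since its class contains a combination of $dx$ and a fixed form supported outside the neck. So, away from $y=0$, the parametrisations of the $L_b$ with $b\in\Pi$ are locally Lipschitz in the two remaining periods. These fibres therefore cover a set of measure zero.

If $B_p$ were the union of two disjoint non-empty compact sets, each would contribute local degree at least one near $p$. This is impossible, so $B_p$ is connected for $p\notin\cC$. For $q\in\cC$, $B_q$ is the decreasing intersection of the closures of the connected sets $\bigcup B_p$, where $p$ ranges over a ball about $q$ with $\cC$ removed. So $B_q$ is also non-empty and connected.

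\emph{The sets $B_p$ are points.} A point of $B_p\setminus\Pi$ is isolated in $B_p$, so we may assume $B_p\subset\Pi$. For small $a>0$, give the slice $\{b_1=a,\ |b|\le\eta\}$ the length metric defined by the norm $\|\theta\|$ on its tangent spaces $\cH$. Let $B_p^a$ be the translate of $B_p$ to this slice. Its distance from the boundary is bounded below, independently of $a$.

We show that its diameter tends to zero with $a$. By (A4), it then follows that the $L_b$ with $b\in B_p$ have the same parametrisation away from $y=0$, hence everywhere. So they have the same periods, and $B_p$ is a point.

We use the following remark. Let $\Psi$ be a smooth map from the slice to $\R^2$, and let $Q$ be an open square containing $\Psi(B_p^a)$. Suppose that $\|\theta\|\le\Lambda|d\Psi(\theta)|$ on $\Psi^{-1}(Q)$, and that $\Lambda\operatorname{diam}Q$ is small. Lifting segments shows that the component of $\Psi^{-1}(Q)$ containing $B_p^a$ maps diffeomorphically onto $Q$. So $\operatorname{diam}B_p^a\le\Lambda\operatorname{diam}Q$.

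Let $(\dot u,\dot v,\dot\mu)$ be the variation at fixed $(x,y,\phi)$ which corresponds to $\theta\in\cH$. By (A4), $\dot\mu=O(r^{7/4}|\theta|)$. By (\ref{flat}),
\begin{equation}\label{var}
h_x=-e^{2\psi}\dot u+O(r^{3/4}|\theta|),\qquad h_y=e^{-\psi}\dot v/r^2+O(r^{-1/4}|\theta|),
\end{equation}
with constants depending only on $K$ and $M$.

If $p\notin\cC$ lies on the necks, let $\Psi$ be the value of $(u,v)$ over the point $(x,y,\phi)(p)$. By (\ref{var}) and (A4), the remark applies with $\Lambda$ independent of $a$, and with $Q$ arbitrarily small as $a\to0$. If $p$ lies outside the necks, let $\Psi$ be the value of $(u,\Img\pi)$ on a normal slice through $p$. On $F\times S^1$ its differential measures the components of $\theta$ along $\partial_x$ and $\nu$. So Lemma~\ref{outer} gives the same conclusion.

Finally let $p=q\in\cC$, and put $x_0=x(q)$ and $\mu_0=e^{\psi(q)}a$. Fix a small $R$ and let $\Psi=(A/R,\ \bar u(x_0,R^2)+\bar u(x_0,-R^2)-2u(q))$, where
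\[
A=\int_{-R^2}^{R^2}\int_0^{\bar v(x_0,y)}\frac{ds\,dy}{2\sqrt{\mu_0^2+s^2+y^2}} .
\]
On a fibre through $q$ we have $|\bar v(x_0,y)|\lesssim|y|$ and $|\bar u(x_0,y)-u(q)|\lesssim\sqrt{|y|}$. So for small $a$, $\Psi(B_q^a)$ lies in a square $Q$ of side $CR$ about the origin.

On $\Psi^{-1}(Q)$ we have $\rho(x_0)\le HR^2$ for a fixed $H$. Indeed $\bar v_y$ is bounded, so $|A|/R^2$ tends to infinity with $|\bar v(x_0,0)|/R^2$. By (A4) and the gradient estimate, $r|\theta|\lesssim N(R)$ along the segment $x=x_0$, $|y|\le R^2$. Along this segment $\psi$ differs from its value at $y=0$ by $O(r)$, and $\bar\mu=\mu_0(1+O(R))+O(r^3)$. Using (\ref{var}) and $\int\mu_0^2r^{-6}dy\lesssim1$, we find
\[
R\,d\Psi(\theta)=\big(c_1T,\ -c_2R(U_++U_-)\big)+O(R^{3/4}N(R)),\qquad c_1,c_2\approx1 .
\]
By Lemma~\ref{axis} we can take $\Lambda\lesssim R^{-1/2}$. So $\limsup_{a\to0}\operatorname{diam}B_q^a\lesssim R^{1/2}$, and $R$ is arbitrary.
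\end{proof}

\section{A compact example}\label{global}

Consider the rational elliptic surface of the Hesse pencil of cubics. It has four singular fibres, all of type $I_3$. Its nine sections form a group $G=\Z_3^2$, which acts by translations. For each singular fibre, one subgroup of order three fixes the nodes. A complementary subgroup $G'$ permutes the components and acts freely near the fibre.

Remove a smooth fibre whose lattice is square, and call the result $\pi:\hat M\to\C$. It is simply connected. It has a $G$-invariant holomorphic volume form with a simple pole along the removed fibre. Asymptotically cylindrical Ricci-flat metrics on such surfaces are due to Tian and Yau \cite{ty} and Hein \cite{hein}. We need one with small fibres.

\begin{lem}\label{alh}
There is a $G$-invariant hyperk\"ahler metric on $\hat M$, exponentially asymptotic to the product of a cylinder and the unit square torus, with the following property. The quotient by $G'$ of a neighbourhood of each singular fibre satisfies (P).
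\end{lem}

\begin{proof}
Gross and Wilson \cite[Sections 3 and 4]{gw2} construct, near an $I_1$ fibre, K\"ahler metrics with small fibre area $s$. These equal the standard semi-flat metric outside a fixed disc, and a translate of the circle-invariant Ooguri--Vafa metric over a smaller disc. They solve the Monge--Amp\`ere equation up to an error $O(e^{-c/s})$, with derivatives. Their curvature, its derivatives, and the inverse of their injectivity radius are bounded by powers of $1/s$. Apply this to the four quotients by $G'$, lift, and average over $G$. The semi-flat metric is $G$-invariant and is asymptotic to a product. So we obtain invariant approximate solutions on $\hat M$.

Let $k$ be a function equal to $\log|\pi|$ on the end, where it is pluriharmonic. The Laplacian is an isomorphism from the sum of $\R k$ and a H\"older space with a small exponential weight onto the corresponding weighted space. Its inverse is bounded by a power of $1/s$. This follows from the Poincar\'e inequality on the compact part, the weighted Poincar\'e inequality on the cylinder, and local Schauder estimates, all of which have constants polynomial in $1/s$. The contraction principle now gives an invariant exact solution at distance $O(e^{-c'/s})$. We rescale it so that the fibres have area one.

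Put $\Lambda=\log(1/s)$. In the rescaled Ooguri--Vafa metric, $\tilde F$ is a surface of revolution $dl^2+\varrho_0(l)^2d\phi^2$. Its diameter, its curvature with derivatives, and its inverse injectivity radius are bounded by powers of $\Lambda$. For this metric, $V=\varrho_0\,\nu\cG$ satisfies
\[
V_{xx}+V_{ll}-(\varrho_0'/\varrho_0)V_l=0 .
\]
It is positive near the poles of $\cG$, where $V\approx\varrho_0^2/d^3$, and it vanishes on the rest of $\{\varrho_0=0\}$. So $V>0$.

The function $V/\varrho_0^2$ satisfies $(\Delta+2\varrho_0''/\varrho_0)(V/\varrho_0^2)=0$ for the smooth metric $dx^2+dl^2+\varrho_0^2g_{S^3}$. A chain of Harnack inequalities gives (P) with a constant at least $\exp(-\Lambda^n)$, for some fixed $n$.

Passing to the exact metric changes $\nabla d\cG$ by $O(\Lambda^ne^{-c'/s}d^{-3})$. For both metrics the gradient of $\cG$ along $\tilde F$ vanishes on $\{\varrho_0=0\}$, by $\Z_3$-invariance. So $\nu\cG$ changes by $O(\Lambda^ne^{-c'/s}\varrho/d^3)$, after increasing $n$. Thus (P) holds for small $s$.
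\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix the metric of Lemma~\ref{alh}. Rotate its complex structure so that the fibres are sL and the axis of the cylinder is sent to a side of the square. The end is then asymptotic to the standard CY structure in coordinates
\[
w_0\in\C/\Z,\quad\Img w_0>0,\qquad w_1\in T^2=\C/(\Z+i\beta\Z),
\]
for some $\beta>0$. The fibration is $(\Img w_0,\Img w_1)$, and $G$ acts by real translations of order three.

Take two copies of $\hat M\times T^2$, with $w_2$ the coordinate on the second factor. For large $T$, truncate them and glue their ends by
\[
(w_0,w_1,w_2)\longmapsto(2iT-w_0,\ w_2,\ w_1).
\]
This map preserves the flat CY structure, the fibration by imaginary parts, and the group $\Gamma=\Z_3^3$ of real translations of order three. So $\Gamma$ acts on the resulting closed manifold $X$. The base of the fibration consists of two solid tori glued by exchanging meridian and longitude, so it is $S^3$.

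The fundamental group of each half comes from its factor $T^2$, which is killed in the other half. So $X$ is simply connected. A CY metric on it then has no flat factor, and its holonomy is $SU(3)$.

Cut off the forms in the usual way. This gives closed invariant forms $(\Omega_T,\omega_T)$ which differ by $O(e^{-cT})$ from the product structures, and equal them away from the middle of the cylinder. Kovalev's gluing theorem \cite[Section 5]{kov} (see also \cite{nord,tal}) applies to the form $\Rl\Omega_T+dt\wedge\omega_T$ on $X\times S^1$. It gives, for large $T$, a cohomologous torsion-free $G_2$ structure at exponentially small distance in $C^k$. The solution is obtained by contraction, so it is invariant under $\Gamma\times S^1$.

The Killing field $\partial_t$ is parallel. So we get a $\Gamma$-invariant CY structure $(\Omega,\omega)$ on $X$, whose distance from $(\Omega_T,\omega_T)$ tends to zero as $T\to\infty$. After a rescaling and a change of phase, both tending to the identity, $[\omega]=[\omega_T]$ and $\Img\Omega$ has integral zero on the fibres.

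Near each of the eight circles of singular fibres, divide by $G'$ and apply Theorem~\ref{local}, with $\Z_3=G/G'$. The surface $M$ and the number $\eta$ are fixed, while $\eps\to0$ as $T\to\infty$. Then lift the fibration to $X$. The lifted fibres are connected triple covers, as they are for the product structure. Their singular points lie on the three curves over $\cC$, which gives $24$ curves in all.

Over the rest of $S^3$ the original fibres have uniformly bounded geometry. There McLean's theorem perturbs them to a smooth sL fibration, $C^1$-close to the original one. On the overlaps the two constructions give the same tori, by local uniqueness. Their labels differ by a diffeomorphism $C^1$-close to the identity, which we remove by interpolation. This gives $f:X\to S^3$.
\end{proof}

\noindent\textbf{Remark.} The manifold $X$ is diffeomorphic to Schoen's fibre product of two rational elliptic surfaces \cite{schoen}. The theorem concerns the metrics constructed above, for all small $s$ and all $T$ large in terms of $s$. We have not treated deformations which break the symmetry $\Gamma$. Nor have we determined which points of the annuli carry singular fibres. Joyce's models \cite{jfib} suggest that they generally form ribbons.

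\end{document}
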